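\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title[Simple closed geodesics of length proportional to the genus]{Simple closed geodesics of length proportional to the genus on random hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

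\begin{abstract}
On a typical hyperbolic surface of large genus, the number of simple closed geodesics first grows exponentially with the length, and eventually grows polynomially, by Mirzakhani's theorem. We determine the law that connects the two regimes. With probability tending to one, a Weil--Petersson random closed surface of genus $g$ has $\exp((2g-2)h(t)+o(g))$ simple closed geodesics of length at most $(2g-2)t$, where $h$ is the Legendre transform of $\log(\pi/(\sin\pi s-\pi s\cos\pi s))$. The proof writes the count as a network of nonnegative tensors on an ideal triangulation, and uses reflection positivity to show that the free energy of this network does not depend on the hyperbolic metric.
\end{abstract}
\maketitle

\section{Introduction}

Fix a closed oriented hyperbolic surface $X$ of genus $g\ge2$, and let $N_X(L)$ be the number of unoriented simple closed geodesics on $X$ of length at most $L$. If self-intersections were allowed, the count would be asymptotic to $e^L/2L$, by Huber's theorem. Simple geodesics are much rarer.

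\begin{theorem}[\cite{Mir08}]\label{thm:mir}
As $L\to\infty$, the ratio $N_X(L)/L^{6g-6}$ has a finite positive limit.
\end{theorem}

This does not say how large $L$ must be in terms of $g$, and shorter geodesics behave differently. Choose $X$ in the moduli space $\cM_g$ according to the Weil--Petersson probability measure, and let $g\to\infty$. Mirzakhani and Petri \cite{MP} described the geodesics of bounded length. Wu and Xue \cite{WX} proved that most closed geodesics significantly shorter than $\sqrt g$ are simple, and that most of those significantly longer are not; see also Dozier and Sapir \cite{DS}.

We show that exponential growth turns into polynomial growth at lengths proportional to $g$, and we compute the growth rate throughout this range. Put
\[
F(s)=\log\frac{\pi}{\sin\pi s-\pi s\cos\pi s}\quad(0<s\le1),
\qquad
h(t)=\min_{0<s<1}\bigl(st+F(s)\bigr)\quad(t>0).
\]
The minimum is attained where $t$ equals
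\[
t(s)=-F'(s)=\frac{\pi^2}{1/s-\pi\cot\pi s},
\]
a function which decreases from $\infty$ to $0$ on $(0,1)$.

\begin{theorem}\label{thm:main}
Let $t>0$, and let $X\in\cM_g$ be Weil--Petersson random. As $g\to\infty$,
\[
\frac{\log N_X\bigl((2g-2)t\bigr)}{2g-2}\longrightarrow h(t)\qquad\text{in probability.}
\]
\end{theorem}

We deduce this from a statement about the series $Z_X(s)=\sum_\beta e^{-s\ell_X(\beta)}$, summed over all simple closed geodesics.

\begin{theorem}\label{thm:Z}
For every $s\in(0,1)$, we have $\frac1{2g-2}\log Z_X(s)\to F(s)$ in probability.
\end{theorem}

\begin{remark}
As $t\to0$ we have $h(t)=t-t^2/2\pi^2+O(t^3)$, and as $t\to\infty$ we have $h(t)=3\log t+3-\log(9\pi^2)+o(1)$. So $h$ joins Huber's $e^L$ to Mirzakhani's $L^{6g-6}$.
\end{remark}

\subsection*{Motivations}
Our starting point is the work of Liu \cite{Liu} and Arana-Herrera \cite{AH}, which refines Mirzakhani's count by recording the lengths of the components of a multi-geodesic. The limiting statistics do not depend on $X$, and are read off from the top-degree part of the Weil--Petersson volume polynomials. An average over moduli space thus describes each individual surface. The reason is the equidistribution of horospheres as $L\to\infty$ in fixed genus. No such theorem is available when $L$ is comparable to $g$, and there the lower-degree terms of the polynomials matter. Theorem~\ref{thm:main} says that the average still describes the typical surface, at the exponential scale.

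\subsection*{Idea of the proof}
The upper bound is a first moment estimate. Nearly all of the paper concerns the lower bound.

We write $e^{-s\ell}$, summed over simple multi-geodesics, as a contraction of copies of one nonnegative trilinear form, with one copy for each triangle of an ideal triangulation (Section~\ref{sec:fock}). Let $\Lambda$ be the norm of this form. The key result, Theorem~\ref{thm:hom}, provides vectors on the edges which almost attain $\Lambda$ on all triangles at once, whatever the metric. Explicit test vectors give $\Lambda^2\ge e^{F(s)}$ (Section~\ref{sec:nested}). The Weil--Petersson measure is invariant under many regluings of the Delaunay triangulation, and a second moment argument over these regluings produces a factor $\Lambda$ for each triangle. A surgery then turns multi-geodesics into connected geodesics at a subexponential cost (Section~\ref{sec:glue}).

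\subsection*{Remark}
The function $\sin\pi s-\pi s\cos\pi s$ appears in the predictions of Saad, Shenker and Stanford \cite{SSS} for large genus volumes. The rigorous volume estimate that we need is in a recent preprint of Wang et al.\ \cite{W}. We use it only for the upper bound.

Several tools come from other subjects. Reflection positivity and repeated reflection are from \cite{OS,FILS}. The product in Section~\ref{sec:fock} is the Wick product of free probability, and its bound is in the spirit of Haagerup's inequality. Controlling second moments by multiplicativity of norms is an idea of Galanis, \v Stefankovi\v c and Vigoda \cite{GSV}. The chain in Section~\ref{sec:nested} is built from the stable subordinator, and is a relative of the M\"obius invariant construction of Curien and Werner \cite{CW}.

\section{Background}

We fix $s\in(0,1)$. The letters $c,C$ denote positive constants. A parameter varies \emph{slowly} with $n$ if it is chosen by a diagonal argument from estimates that hold for each fixed value.

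\subsection{Weil--Petersson volumes}
Let $V_{g,k}(L_1,\dots,L_k)$ be the volume polynomials, which have nonnegative coefficients, and let $V_{g,k}$ be their constant terms. By \cite{Mir13,MZ}, with $m=2g-2+k$,
\begin{equation}\label{eq:V}
V_{g,k}\le C(4\pi^2)^m(m-1)!,\qquad
\frac{c}{\sqrt g}(4\pi^2)^{2g-1}(2g-2)!\le V_{g,1}\le CgV_{g,0}.
\end{equation}
The first bound is uniform in $k$ because $V_{g-1,k+4}\le V_{g,k+2}$. The function $\sigma t(\sigma)=\pi^2/\sum_{j\ge1}2(j^2-\sigma^2)^{-1}$ decreases from $3$ to $0$ on $(0,1)$.

\begin{theorem}[{\cite[theorem on all adjacent degrees]{W}}]\label{thm:W}
Write $V_{g,1}(L)=\sum_{k=0}^{3g-2}a_kL^{2k}/(2k+1)!$, and define $s_k\in(0,1)$ by $s_k\,t(s_k)=(2k+1)/(2g-1)$. Uniformly for $0\le k<3g-2$,
\[
a_{k+1}/a_k=(s_k/2)^2\bigl(1+O(g^{-1/8})\bigr).
\]
\end{theorem}

\subsection{Decorated surfaces}
We follow Penner \cite{Pen87,Pen92}. A \emph{decorated point} is an ideal point of the hyperbolic plane together with a horocycle around it, or equivalently a nonzero vector $\pm\xi\in\RR^2$. The $\lambda$-length of two such points is $\lambda(\xi,\eta)=|\det(\xi,\eta)|=e^{d/2}$, where $d$ is the signed distance between the horocycles. The \emph{width} of the corner $b$ of a decorated triangle $abc$ is the length $\lambda(a,c)/(\lambda(a,b)\lambda(b,c))$ of its horocyclic arc.

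A gluing of oriented ideal triangles, with a number $u_e=\log\lambda_e$ on each edge, defines a \emph{decorated surface}. This is a complete hyperbolic surface, possibly disconnected, with a horocycle around each cusp. The shear $\sigma_e$ is the alternating sum of $u$ over the sides of the quadrilateral around $e$. The \emph{centers} of the triangles are the centers of their inscribed discs, which are disjoint and congruent.

Almost every decorated surface has a unique \emph{Delaunay triangulation}. It is characterized by
\begin{equation}\label{eq:del}
\frac{\lambda_1^2+\lambda_2^2-\lambda_e^2}{\lambda_1\lambda_2}+\frac{\lambda_3^2+\lambda_4^2-\lambda_e^2}{\lambda_3\lambda_4}>0
\end{equation}
at every edge $e$, where $\lambda_1,\lambda_2$ and $\lambda_3,\lambda_4$ belong to the other sides of its two triangles. The $\lambda$-lengths of a Delaunay triangle satisfy the triangle inequalities. In the universal cover, some point is at equal signed distance from its three horocycles, and no closer to any other.

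The Weil--Petersson form has constant coefficients in the coordinates $u_e$, and its integral normal form is computed in \cite[\S2]{BL}. It follows that, on connected surfaces with $n$ triangles and $k$ horocycles of lengths $l_i$,
\begin{equation}\label{eq:meas}
\prod_e du_e=c_{n,k}\,d\mathrm{vol}_{\mathrm{WP}}\prod_i d\log l_i,\qquad c_{n,k}=c_0^{\,n}e^{O(k)},
\end{equation}
for a universal constant $c_0$.

Let $b(x)$ be the least signed distance from a lift of $x$ to a lifted horocycle. This function is $1$-Lipschitz. If $p$ is the center of a Delaunay triangle $v$, then
\begin{equation}\label{eq:b}
b(p)=\min_{e\subset v}u_e+O(1).
\end{equation}
Indeed, the distances $d_i$ from $p$ to the three horocycles of $v$ are $-\log(\text{width})+O(1)$, so $\min d_i=\min u_e+O(1)$ by the triangle inequalities. Let $o$ be the equidistant point and $r$ the common distance. One of the three rays from $p$ to the vertices makes an angle at least $2\pi/3$ with the direction of $o$. Hence $\min d_i\le r-d(p,o)+O(1)\le b(p)+O(1)$.

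\subsection{Zigzags}
A \emph{zigzag} at $e$ is a passage of a curve through the quadrilateral around $e$ between two opposite sides. Its sign records which pair of sides is used. Its \emph{core} is the point where it crosses the common perpendicular of the other pair. If $|\sigma_e|\le A$, the core lies within a distance $C_A$ of the adjacent centers.

Multi-geodesics are always simple, with components counted with multiplicity. A multi-geodesic $\alpha$ is determined by its signed zigzag counts $x_e(\alpha)$, which are Thurston's shear coordinates.

\begin{lemma}\label{lem:count}
Let $D$ be a nonempty set of edges. As $\alpha$ ranges over the multi-geodesics of length at most $L$, the vector $(x_e(\alpha))_{e\in D}$ takes at most $\exp(\sum_{D}|\sigma_e|)\,(C+CL/|D|)^{2|D|}$ values.
\end{lemma}

\begin{proof}
A zigzag at $e$ has length at least $ce^{-|\sigma_e|}$. So $|x_e|\le Ce^{|\sigma_e|}\ell_e$, where $\ell_e$ is the length of $\alpha$ in the quadrilateral, and $\sum\ell_e\le3L$. Choose first the integer parts of the $\ell_e$, and then the $x_e$.
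\end{proof}

\section{Fock spaces}\label{sec:fock}

\subsection{One strand}
Let $\Pi$ be a half-plane, and let $\theta$ be the reflection in its boundary. Introduce a symbol $v_\mu$ for each finite formal sum $\mu=\sum\mu_i[\xi_i]$, where the $\xi_i$ are decorated points of the open ideal arc of $\Pi$, and the $\mu_i$ are real numbers with sum $1$. For two half-planes with disjoint interiors, put
\begin{equation}\label{eq:pair}
(v_\mu,v_\nu)=\prod_{i,j}\lambda(\xi_i,\eta_j)^{-2s\mu_i\nu_j},\qquad\nu=\sum\nu_j[\eta_j].
\end{equation}
Let $H(\Pi)$ be the Hilbert space generated by the $v_\mu$ with $\langle v_\mu,v_\nu\rangle=(v_\mu,v_{\theta\nu})$.

To see that this form is positive, take the arc to be the positive quadrant of $\RR^2$. Put $|\xi|=(\xi_1+\xi_2)/\sqrt2$ and $z(\xi)=(\xi_1-\xi_2)/(\xi_1+\xi_2)$. Then
\[
\lambda(\xi,\theta\eta)=\xi_1\eta_2+\xi_2\eta_1=|\xi||\eta|\bigl(1-z(\xi)z(\eta)\bigr).
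\]
Let $\Phi(z)=\sum_{k\ge1}\sqrt{2s/k}\,N_kz^k$, with independent standard Gaussians $N_k$ generating a probability space $\Omega$. Its covariance is $-2s\log(1-zz')$. With $\Phi(\mu)=\sum\mu_i\Phi(z(\xi_i))$, the formula
\[
v_\mu=\prod_i|\xi_i|^{-2s\mu_i}\exp\bigl(\Phi(\mu)-\tfrac12\Var\Phi(\mu)\bigr)
\]
identifies $H(\Pi)$ with the real space $L^2(\Omega)$. We write $v_\xi$ for $v_{[\xi]}$. For $\xi_0=(1,1)/\sqrt2$ we have $v_{\xi_0}=1$.

Let $L_t$ and $R_t$ be the upper and lower unipotent matrices with off-diagonal entry $t$.

\begin{lemma}\label{lem:rho}
For a nonnegative matrix $M$ of determinant $\pm1$, the rule $\rho(M)v_\mu=v_{M\mu}$ defines a positivity preserving contraction of $L^2(\Omega)$. We have $\rho(L_t)=e^{-tP}$ and $\rho(R_t)=e^{-tP'}$ for self-adjoint operators $P,P'\ge0$. For every $\epsilon>0$, $\|e^{-\epsilon P}e^{-\epsilon P'}\|<1$.
\end{lemma}

\begin{proof}
On the span of the $v_\mu$, the adjoint of $\rho(M)$ is $\rho(M^\sharp)$, where $\sharp$ exchanges the diagonal entries. So $\rho(M)$ is well defined, diagonal and antidiagonal matrices act unitarily, and $\rho(L_t)$ is symmetric. For a unit vector $v$ in the span, repeated use of Cauchy--Schwarz gives $\|\rho(L_t)v\|\le\|\rho(L_{2^kt})v\|^{2^{-k}}$. The norm on the right grows at most polynomially in $2^k$, so $\rho(L_t)$ is a contraction. The same holds for $R_t$. These matrices generate the semigroup, and strong continuity in $t$ is clear on the span.

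Let $\alpha,\beta$ be formal sums of total mass zero, supported on points with $|\xi|=1$. Apply the contraction property to $[\xi_0]+t\alpha$ and let $t\to\infty$. This gives $\Var\Phi(M\alpha)\le\Var\Phi(\alpha)$. Now $\log\langle\rho(M)e^{\Phi(\alpha)},e^{\Phi(\beta)}\rangle$ is an affine function of $(\alpha,\beta)$ plus the quadratic form
\[
\tfrac12\Var\Phi(\alpha)+\tfrac12\Var\Phi(\beta)+\Cov(\Phi(M\alpha),\Phi(\beta))\ge0.
\]
For any finite supports, the pairing is therefore the Laplace transform of a positive Gaussian measure. Hence $\langle\rho(M)f^2,f'^2\rangle\ge0$ for exponential polynomials $f,f'$. Their squares are dense in the positive cone, which proves positivity.

For $M=L_\epsilon R_\epsilon$, let $\xi$ be the Perron vector of $M^\sharp M$. The positive function $v_\xi$ is an eigenfunction of $\rho(M)^*\rho(M)$ with eigenvalue less than $1$. Schur's test gives the last claim.
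\end{proof}

Thus each $H(\Pi)$ has a natural positive cone. Inclusions of half-planes induce positivity preserving contractions. The pairing \eqref{eq:pair} has norm at most $1$ and is nonnegative on the cones.

\subsection{Many strands}
Let $\cF(\Pi)=\bigoplus_{w\ge0}H(\Pi)^{\otimes w}$, with the tensor factors read counterclockwise. This is again an $L^2$ space. Isometries act on these spaces, and those reversing the orientation reverse the order of the factors. A vector \emph{on} $(a,b)$ is an element of $\cF(\Pi)$, where $\Pi$ has the counterclockwise arc from $a$ to $b$.

Let $\Pi_1,\dots,\Pi_k$ have disjoint interiors and be in counterclockwise order. Given simple tensors $f_i\in\cF(\Pi_i)$, write all their factors around a circle. Consider the non-crossing perfect matchings which never join two factors of the same $f_i$. The \emph{bracket} $[f_1,\dots,f_k]$ is the sum, over these matchings, of the products of the pairings \eqref{eq:pair}. It is invariant under isometries, nonnegative on nonnegative vectors, and $[f,\theta f]=\|f\|^2$.

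For $f_1$ on $(a,b)$ and $f_2$ on $(b,c)$, define $f_1f_2$ on $(a,c)$ as follows. Pair the last $j$ factors of $f_1$ with the first $j$ factors of $f_2$ in nested order, include the other factors in the larger half-plane, and sum over $j\ge0$. This product is associative, and
\[
[f_1,f_2,f_3,\dots,f_k]=[f_1f_2,f_3,\dots,f_k].
\]

For $\lambda_1,\lambda_2,\lambda_3>0$, let $\mathrm{Hex}(\lambda_1,\lambda_2,\lambda_3)$ be the decorated ideal hexagon $a_1b_1a_2b_2a_3b_3$ whose sides have $\lambda$-length $1$ and in which $\lambda(a_i,a_{i+1})=\lambda_i$. The decorations identify the space on each side with the standard one.

\begin{lemma}\label{lem:bound}
The bracket on the three sides of an ideal triangle has a finite norm $\Lambda$. The bracket of six unit vectors on $\mathrm{Hex}(\lambda_1,\lambda_2,\lambda_3)$ extends holomorphically near each positive triple. The neighborhood, and a bound on it, can be chosen independently of the vectors.
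\end{lemma}

\begin{proof}
Decorate the triangle so that its sides also have $\lambda$-length $1$. In either polygon, two sides are paired through $\rho(M)$, where $M$ is the matrix of $\lambda$-lengths between their endpoints. These lengths are rational functions of the $\lambda_i$.

For adjacent sides the operator is $e^{-yP}$ or $e^{-yP'}$, where $y$ is the width of the corner, and the generator is the one fixing the common vertex. For non-adjacent sides $M$ has positive entries. It can locally be written as $M_0L_aR_bL_c$, with $M_0$ a fixed diagonal or antidiagonal matrix and $a,b,c>0$ analytic in the $\lambda_i$. On a small complex neighborhood all of $y,a,b,c$ have real part at least $2\epsilon$, and the operators extend holomorphically. Put $B=e^{-\epsilon P}$, $B'=e^{-\epsilon P'}$ and $q=\|BB'\|<1$. Each corner operator is a contraction with a factor $B$ (or $B'$) at both ends. Every other operator has norm at most $q$.

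A matching is determined by the numbers $n_{ij}$ of pairs joining sides $i$ and $j$. Suppose that side $i$ has $j$ and $j'$ pairs at its two corners and $d$ other pairs. Associate with it the number
\[
q^{d/2}\|S_{j,d,j'}f_i\|,\qquad S_{j,d,j'}=B^{\otimes j}\otimes1^{\otimes d}\otimes B'^{\otimes j'},
\]
where $S_{j,d,j'}$ acts on the component of degree $j+d+j'$. By Cauchy--Schwarz, the term of the matching is bounded by the product of these numbers. Each $n_{ij}$ occurs for exactly two sides. A second use of Cauchy--Schwarz therefore bounds the whole sum by
\[
\prod_i\Bigl(\sum_{j,d,j'}(d+1)^2q^d\|S_{j,d,j'}f_i\|^2\Bigr)^{1/2}.
\]
For $r\ge0$ we have $\|S_{j,d,j'}S_{j+r,d,j'-r}\|\le q^{\max(r-d,0)}$. Schur's test for this matrix of operators gives $\sum_{j,j'}\|S_{j,d,j'}f_i\|^2\le C(d+1)\|f_i\|^2$. The lemma follows.
\end{proof}

\section{Homogeneity}

A decorated geodesic has a midpoint, halfway between its two horocycles. We use it to identify the space on either side of the geodesic with the standard one. A vector is \emph{symmetric} if it is invariant under the reflection exchanging the two decorated endpoints. Let $T_{\lambda_1\lambda_2\lambda_3}$ be the bracket on the decorated triangle with these $\lambda$-lengths. All these forms have norm $\Lambda$.

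\begin{theorem}\label{thm:hom}
There are sequences of nonnegative symmetric vectors $\psi_\lambda$, for $\lambda>0$, of norm at most $1$, such that $T_{\lambda_1\lambda_2\lambda_3}(\psi_{\lambda_1},\psi_{\lambda_2},\psi_{\lambda_3})\to\Lambda$ for all $\lambda_1,\lambda_2,\lambda_3>0$.
\end{theorem}

\begin{proof}
All vectors below are sequences of vectors of norm at most $1$, and $\approx$ means that the difference tends to zero. Write $f_1\circ f_2=\Lambda^{-1}f_1f_2$, so that $\|f_1\circ f_2\|\le\|f_1\|\|f_2\|$. A subscript on $\circ$ indicates the width of the corner. We use the case of equality in Cauchy--Schwarz:
\begin{itemize}
\item[$(*)$] If $[f_1,f_2,f_3]\to\Lambda$ on a triangle, then $f_1\circ f_2\approx\theta f_3$, and likewise after cyclic permutation. If $\|f_1\circ f_2\|\to1$, this applies to $f_3=\theta(f_1\circ f_2)$.
\end{itemize}

Choose nonnegative unit vectors $f,f'$ with $\|f\circ f'\|\to1$. Decorate the side $(a,b)$ of $f$ so that $\lambda(a,b)=1$. We write $f$ for each of its images under orientation preserving isometries, and $f^*$ for its mirror images. Put $\psi_\lambda=f\circ_\lambda f^*$. This is a nonnegative symmetric vector on a side of $\lambda$-length $\lambda$. Moreover
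\[
\Lambda^{-1}T_{\lambda_1\lambda_2\lambda_3}(\psi_{\lambda_1},\psi_{\lambda_2},\psi_{\lambda_3})=\Lambda^{-4}[f,f^*,f,f^*,f,f^*]
\]
on $\mathrm{Hex}(\lambda_1,\lambda_2,\lambda_3)$. By Lemma~\ref{lem:bound} and Montel's theorem, we may assume that this converges to a real-analytic function $\Theta(\lambda_1,\lambda_2,\lambda_3)$. It is symmetric in its arguments. We show that $\Theta=1$.

\smallskip\noindent\emph{Step 1: two factors.}
Let
\[
E=\{x:\|f\circ_xf^*\|\to1\},\qquad E^*=\{x:\|f^*\circ_xf\|\to1\}.
\]
The square of either norm is $\Lambda^{-2}[f,f^*,f,f^*]$ on a quadrilateral whose widths alternate between $x$ and $2/x$. So $E^*=2/E$. We also have $\Lambda^{-2}[f,f',\theta f',\theta f]\to1$. Cutting this quadrilateral along its other diagonal gives $\|\theta f\circ f\|\to1$, so $E^*$ is nonempty.

Let $x\in E$, and let $aa'b$ be a counterclockwise triangle with $\lambda(a,b)=\lambda(a',b)=1$ and width $x$ at $b$. By $(*)$, the copy of $f$ on $(a,b)$ is $\approx f_3\circ f$, for some $f_3$ on $(a,a')$ and the copy of $f$ on $(a',b)$. Widths add, so
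\[
\|f\circ_yf^*\|\le\|f\circ_{x+y}f^*\|+o(1)\qquad(y>0).
\]
Thus $E$ is closed under addition, and in the same way so is $E^*$. Since $E^*=2/E$, both sets are invariant under multiplication by positive rationals.

\smallskip\noindent\emph{Step 2: isosceles triangles.}
Let $x\in E$, and let $y>2/x$ be a rational multiple of $2/x$. Place $f\circ_xf^*\circ_yf$ on consecutive points $a,b,a',b'$. Let $\bar b$ be the reflection of $b$ in the geodesic $aa'$. The width at $a'$ between $b$ and $\bar b$ is $2/x$, so $b'$ lies between $a'$ and $\bar b$.

The vectors $f\circ_xf^*$ on $(a,a')$, $f$ on $(a',\bar b)$ and $f^*$ on $(\bar b,a)$ satisfy the hypothesis of $(*)$. So multiplying the first on the left by the third gives, up to $\approx$, the copy of $f^*$ on $(\bar b,a')$. It follows that
\[
\|f\circ_xf^*\circ_yf\|\ge\|f^*\circ_{y-2/x}f\|-o(1)\longrightarrow1.
\]
The square of the left side is the normalized bracket on the hexagon obtained by reflecting in $ab'$. This is $\mathrm{Hex}(x,2x/(xy-1),x)$. Hence $\Theta(x,x,z)=1$ on a dense subset of $\{z<2x\}$. By analyticity, $\Theta(x,x,z)=1$ for all $x,z>0$.

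\smallskip\noindent\emph{Step 3: all triangles.}
Call a decorated triangle good if $\Theta=1$ on it. If three of the four triangles spanned by four decorated points are good, then so is the fourth. Indeed, put the vectors $\psi_\lambda$ on the sides of the quadrilateral. By $(*)$, when the triangle on one side of a diagonal is good, $\Lambda^{-2}$ times the bracket tends to the value of $\Theta$ on the other side. Now compare the two diagonals.

Take points $p_1,p_2,p_3$ with $\lambda_{12}=x$, $\lambda_{13}=y$ and $\lambda_{23}=z\ne x$. Put $o=(x/y)(p_1\pm p_3)$. Then $\lambda(o,p_1)=\lambda(o,p_3)=x$, and $\lambda(o,p_2)$ takes the two values $x|x\pm z|/y$. The triangles $op_1p_2$ and $op_1p_3$ are isosceles. So the set $\{y:\Theta(x,y,z)=1\}$ is invariant under $y\mapsto x|x\pm z|/y$, and by symmetry under $y\mapsto z|x\pm z|/y$. It contains $x$, and it is invariant under the multiplicative group generated by $z/x$ and $(x+z)/|x-z|$. This group is dense in $(0,\infty)$ for all but countably many values of $z/x$. By continuity, $\Theta=1$.
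\end{proof}

We next replace these spaces by finite-dimensional ones. Suppose that each triangle of a surface carries a tensor on $\cA^3$, where $\cA$ is a finite set with an involution. To \emph{contract} an edge is to sum over the labels of its two sides, identified through the involution.

\begin{lemma}\label{lem:finite}
Let $\cL\subset(0,\infty)$ be finite and let $\delta>0$. There are such a set $\cA$, constants $w_0$ and $C_*$, invariant nonnegative unit vectors $\psi_\lambda\in\RR^\cA$, and nonnegative tensors $T_{\lambda_1\lambda_2\lambda_3}$ on $\cA^3$, indexed by elements of $\cL$ and compatible with all isometries of triangles, with the following properties.
\begin{enumerate}
\item Each tensor has norm at most $\Lambda$ as a trilinear form, and $T_{\lambda_1\lambda_2\lambda_3}(\psi_{\lambda_1},\psi_{\lambda_2},\psi_{\lambda_3})\ge(1-\delta)\Lambda$.
\item On a decorated surface with $N$ triangles and $\lambda$-lengths in $\cL$, the contraction of all edges is at most
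\[
e^{\delta N}\sum_\alpha C_*^{|\alpha|}e^{-s\ell(\alpha)}.
\]
Here $\alpha$ ranges over the normal multicurves meeting each edge at most $w_0$ times, $|\alpha|$ is the number of components, and peripheral components have length $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $x$ given by $z=\tanh(x/2)$, the process $\Phi$ has stationary ergodic increments and variance $4s\log\cosh(x/2)$. So $\Phi=o(|x|)$ almost surely, and $\sup_{|\xi|=1}v_\xi$ is almost surely finite. Let $\Omega_0$ be the set where it is at most $W$. Take a finite partition of $\Omega_0$, invariant under the reflection $z\mapsto-z$. Let $Q$ be the orthogonal projection onto the span of the indicators of its cells.

Let $\cA$ be the orthonormal basis of tensor products of at most $w_0$ normalized indicators. Restrict the forms $T$ to its span. Project the vectors of Theorem~\ref{thm:hom} and normalize them. Then (1) holds if $w_0$ and $W$ are large and the partition is fine enough.

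The contraction in (2) is a sum over normal multicurves. A component crossing $k$ edges contributes the trace of $K=Q\rho(M_k)\cdots Q\rho(M_1)Q$. The nonnegative matrices $M_i$ come from a finite set, and their product is the holonomy of the component. By positivity, this trace is at most $\langle1,K1\rangle$ divided by the least measure of a cell.

Fix a block length $k_0$ and $\epsilon>0$. Refine the partition so that $Qv_\xi\le(1+\epsilon)v_\xi$ for the finitely many images $\xi$ of $\xi_0$ under products of at most $k_0$ of the matrices. We also have $Qv_\xi\le W|\xi|^{-2s}$ for every $\xi$, and $|M\xi_0|\ge\|M\|/2$. So a block of $j\le k_0$ factors with product $M$ sends $1$ to a function bounded by $4W(1+\epsilon)^j\|M\|^{-2s}$. The product of the norms of the blocks is at least $e^{\ell/2}$. Therefore
\[
\langle1,K1\rangle\le(4W)^{k/k_0+1}(1+\epsilon)^ke^{-s\ell}.
\]
There are at most $3w_0N/2$ crossings in total, so (2) holds for large $k_0$ and small $\epsilon$.
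\end{proof}

\section{Nested intervals}\label{sec:nested}

\begin{proposition}\label{prop:Lambda}
We have $\Lambda^2\ge e^{F(s)}>1$.
\end{proposition}

Put $\kappa=s\sin(\pi s)/\pi$ and $m=1/s-\pi\cot\pi s$, so that $\kappa m=e^{-F(s)}$. For real intervals $J'=(u,v)\subset J=(x,y)$, set
\[
p(J,J')=\kappa\,(u-x)^{s-1}(v-u)^{-1-s}(y-v)^{s-1}(y-x)^{1-s}.
\]
The measure $p(J,J')\,du\,dv$ is M\"obius invariant, so its mass on $\{J'\ni b\}$ does not depend on $b\in J$. Average over a uniform point $b$. A beta integral shows that the mass is $1$, and that $|J'|/|J|$ has the law $\mathrm{Beta}(1-s,2s)$. For this law the mean of $-\log$ is $\frac{\Gamma'}{\Gamma}(1+s)-\frac{\Gamma'}{\Gamma}(1-s)=m$.

So for each $b$ there is a Markov chain of nested intervals $J_k\ni b$. If $b$ is uniform in $J_0$, then $J_k$ has density $|J|\,p^k(J_0,J)/|J_0|$, where $p^k$ is the iterated kernel, and $-\log|J_k|$ is a random walk with mean step $m$. By invariance, the intervals shrink to $b$ almost surely for every $b$. Also by invariance, there is a function $\gamma$ with
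\[
G(J,J'):=|J'|^2\sum_{k\ge1}p^k(J,J')=\gamma\Bigl(\log\frac{(u-x)(y-v)}{|J||J'|}\Bigr).
\]

\begin{lemma}\label{lem:renew}
As $R\to\infty$, the measures $\gamma(R+r)\,dr$ converge vaguely to $dr/m$.
\end{lemma}

\begin{proof}
Take $J_0=(0,1)$. The renewal density of the walk at $-\log\epsilon$ is
\[
\int_0^{1-\epsilon}G(J_0,(x,x+\epsilon))\,dx=(1-\epsilon)\int_0^1\gamma\bigl(R+\log(x(1-x))\bigr)\,dx,\qquad R=\log\frac{(1-\epsilon)^2}\epsilon.
\]
By Blackwell's theorem its translates converge vaguely to $1/m$. Since $\gamma\ge0$, the integrals of $\gamma$ over unit intervals are bounded near $+\infty$. The law of $\log(x(1-x))$ has an exponential tail. So every vague limit of the translates of $\gamma$ is translation bounded, and its convolution with the reflection of this law is $1/m$. The Fourier transform of the law is $\Gamma(1+it)^2/\Gamma(2+2it)$, which never vanishes. Wiener's Tauberian theorem identifies the limit.
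\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Lambda}]
Decorate each $x\in\RR$ by the vector $(x,1)$. For an interval $I=(a,b)$, put
\[
\phi_I=\sum_{w\ge0}\kappa^{w/2}\int_{a=x_0<x_1<\dots<x_{w+1}=b}\ \prod_{i=0}^w(x_{i+1}-x_i)^{s-1}\;v_{x_1}\otimes\dots\otimes v_{x_w}\,dx_1\cdots dx_w.
\]
Under a M\"obius map, the derivatives at the interior points cancel. So $\phi_I$ makes sense for any arc with decorated endpoints. For disjoint closed arcs $D_i$ with complementary arcs $I_i$, let $U(D_0,D_1,\dots)$ be the bracket of the $\phi_{I_i}$ divided by $\prod\lambda(\partial D_i)^{s-1}$. It is a sum of nonnegative terms, and does not depend on the decorations.

Put $\infty$ in $D_0$, and let $J_0$ be the complement of $D_0$. For two arcs, the matchings are chains of intervals between $J_0$ and $D_1$. Comparing weights gives
\begin{equation}\label{eq:U2}
U(D_0,D_1)=\kappa^{-1}G(J_0,D_1).
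\end{equation}
For three arcs, keep only the matchings with at least one pair around each of $D_1$ and $D_2$. Let $J',J''$ be the outermost such pairs. We get
\[
U(D_0,D_1,D_2)\ge\kappa^{-2}\int G(J',D_1)G(J'',D_2)\sum_{k\ge0}\int p^k(J_0,J)\,p_2(J;J',J'')\,dJ\,dJ'\,dJ''.
\]
Here $p_2$ is $\kappa^2|J|^{1-s}(|J'||J''|)^{-1-s}$ times the $(s-1)$-th powers of the lengths of the three components of $J\smallsetminus(J'\cup J'')$.

Fix $b_1<b_2$ in $J_0$. If $b_1\in J'$ and $b_2\in J\smallsetminus J'$, integrating $p_2$ over $J''\ni b_2$ gives $p(J,J')$. So the total mass of the weight on $\{J'\ni b_1,\ J''\ni b_2\}$ is the probability that the chain around $b_1$ eventually excludes $b_2$, which is $1$. Let $D_1,D_2$ shrink to $b_1,b_2$. The arguments of $\gamma$, minus $\log(1/|D_i|)$, converge smoothly on compact sets to submersions of $J'$ and of $J''$. Approximating the weight from below by compactly supported continuous functions, we obtain from Lemma~\ref{lem:renew} that
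\begin{equation}\label{eq:U3}
\liminf U(D_0,D_1,D_2)\ge(\kappa m)^{-2}.
\end{equation}

Now take a regular ideal triangle in the disc. Center $D_0,D_1,D_2$ at its vertices, with lengths $\epsilon_0,\epsilon,\epsilon$. The three vectors $\phi_{I_i}$ lie on its sides. The squared norm $[\phi_{I_i},\theta\phi_{I_i}]$ is given by \eqref{eq:U2}. For an endpoint $a$ of $D_j$, the ratio $\lambda(a,\theta a)/\lambda(\partial D_j)$ tends to $1$ as $D_j$ shrinks, with rotation invariant decorations. The definition of $\Lambda$ therefore gives
\[
U(D_0,D_1,D_2)\le(1+O(\epsilon_0))\,\Lambda\,\kappa^{-3/2}\bigl(\gamma(r_0)\gamma(r_1)\gamma(r_2)\bigr)^{1/2}.
\]
Each $r_i$ is an asymptotically linear function of $\log(1/\epsilon)$. Average over a unit interval of $\log(1/\epsilon)$. Lemma~\ref{lem:renew} and the inequality of arithmetic and geometric means give a sequence $\epsilon\to0$ with $\prod\gamma(r_i)\le m^{-3}+o(1)$. Compare with \eqref{eq:U3} and let $\epsilon_0\to0$. We find $\Lambda\ge(\kappa m)^{-1/2}$.
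\end{proof}

\section{Random gluings}\label{sec:glue}

In this section $X\in\cM_{g,1}$ has one cusp, and carries its Delaunay triangulation with $n=4g-2$ triangles. For an edge $e_0$, sum $e^{-s\ell_X(\beta)}$ over the simple closed geodesics $\beta$ disjoint from $e_0$. Let $Z_X^*$ be the largest of these sums.

\begin{theorem}\label{thm:cusp}
For every $\epsilon>0$, the Weil--Petersson probability that $Z^*_X\ge\Lambda^{(1-\epsilon)n}$ tends to $1$.
\end{theorem}

By Hide's theorem \cite{Hide}, with probability tending to $1$ the Laplacian of $X$ has no spectrum in $(0,1/8)$. We then say that $X$ has a \emph{gap}.

Let $\cE_n$ be the space of gluings of $n$ labeled triangles, with any number of cusps and components, together with a vector $u$ such that
\[
\eqref{eq:del}\text{ holds at every edge},\qquad\text{the mean of $u$ lies in }[0,1],\qquad\sum|u_e|\le C_0n.
\]
The constant $C_0$ is chosen below. One of the two sides forming each edge is marked as its \emph{tail}, and the other as its \emph{head}. We give $\cE_n$ the product of counting measure and Lebesgue measure. Let $\cE_n^1$ be the part with one cusp.

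Put $A_n=\log\log\log\log n$, and divide $\RR$ into \emph{cells} of length $\eta_n=1/\log\log n$. The \emph{color} of an edge is the ordered list of the cells containing $u$ on the sides of its tail and head triangles, each read from that edge. An edge is \emph{safe} if these cells lie in $[-A_n,A_n]$ and \eqref{eq:del} holds for all values in them. For large $n$, safe edges have at most $\sqrt{\log n}$ colors. An edge is \emph{movable} if all sides of its two triangles are safe, and at least $n/\log n$ such edges have its color.

Permute the heads of the movable edges of each color, keeping each value $u_e$ with its tail. This preserves all colors, and the exact values around the unsafe edges. It is therefore a measure preserving action of a finite group on $\cE_n$. We call its orbits \emph{classes}.

Finally, given a sequence of surfaces $X$, a \emph{double} of $X$ is a sequence of decorated surfaces $Y$ of the following kind. Take a complex $K$ made of $n-o(n)$ triangles of $X$, glued along all but $o(n)$ of their common edges. Call the other sides \emph{free}. Change the numbers $u_e$ by $o(1)$, so that the resulting copy of $K$ is $(1+o(1))$-bi-Lipschitz to $K$, triangle by triangle. Form $Y$ from this copy and its mirror image by pairing the free sides. We also require that
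\begin{equation}\label{eq:UI}
\lim_{A\to\infty}\limsup_{n\to\infty}\frac1n\sum_{e\subset Y,\ |u_e|>A}|u_e|=0.
\end{equation}
Let $Z_{Y,k}$ be the sum of $e^{-s\ell_Y(\alpha)}$ over the multi-geodesics $\alpha$ on $Y$ with at most $k$ components.

Theorem~\ref{thm:cusp} follows from three propositions.

\begin{proposition}\label{prop:A}
If $C_0$ is large, the law of a random surface from $\cE_n^1$ is within $o(1)$ of the Weil--Petersson law in total variation. With probability tending to $1$, all but $o(n)$ of its edges are movable. Moreover, $\cE_n^1$ has relative measure $e^{-o(n)}$ in $\cE_n$.
\end{proposition}

\begin{proposition}\label{prop:B}
Let $\cC_n$ be classes in which all but $o(n)$ edges are movable, and let $\cB_n\subset\cC_n\cap\cE_n^1$ have density $e^{-o(n)}$ in $\cC_n$. Along a subsequence, some $X\in\cB_n$ has a double $Y$ with $Z_{Y,k}\ge\Lambda^{2n-o(n)}$ for some $k=o(n)$.
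\end{proposition}

\begin{proposition}\label{prop:C}
Let $X\in\cE_n^1$ have a gap, let $Y$ be a double of $X$, and let $k=o(n)$. Then $Z_{Y,k}\le e^{o(n)}(1+Z_X^*)^2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Suppose that the theorem fails. Consider the surfaces in $\cE_n^1$ which have a gap, have $o(n)$ unmovable edges, and satisfy $Z_X^*<\Lambda^{(1-\epsilon)n}$. By Proposition~\ref{prop:A}, along a subsequence they have relative measure $e^{-o(n)}$ in $\cE_n$. So they have density $e^{-o(n)}$ in some class. Propositions~\ref{prop:B} and~\ref{prop:C} now give a contradiction, since $\Lambda>1$.
\end{proof}

\subsection{The Delaunay triangulation}
\begin{proof}[Proof of Proposition~\ref{prop:A}]
By \eqref{eq:meas}, Lebesgue measure on the one-cusp Delaunay gluings, modulo adding a constant to $u$, induces the Weil--Petersson law. These gluings have no self-folded triangles. Each has volume at least $c^n$, because \eqref{eq:del} holds when $u$ is nearly constant.

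Suppose that $X$ has a gap, and choose the horocycle so that the mean of $b$ lies in $[0,1]$. The Poincar\'e inequality gives $\int_Xb^2\le Cn$. By \eqref{eq:b}, $\sum_v|\min_vu|\le Cn$, where $v$ runs over the triangles. Put $r_v=\max_vu-\min_vu$, and fix the integer parts of all $\min_vu$ and $r_v$. By the triangle inequalities, the three values on $v$ lie in a set of volume at most $Ce^{-r_v}$. Each variable belongs to two triangles. By Cauchy--Schwarz, the corresponding set of vectors $u$ has volume at most $\prod_vCe^{-r_v/2}$. Sum over the integer parts and compare with $c^n$. We find that $\sum r_v\le C'n$ with probability tending to $1$. The first claim follows.

Only $O(n/A_n)$ edges are unsafe because of a large value of $u$. At every other unsafe edge $e$, the left side of \eqref{eq:del} is at most $e^{CA_n}\eta_n$. Given the four neighboring values, this confines $u_e$ to an interval of length $e^{CA_n}\eta_n=o(1)$. Among $\delta n$ such edges there are $\delta n/5$ of which no two share a triangle. The region $\sum|u_e|\le C_0n$ meets at most $C^n$ unit cubes. So this event has probability at most $C^no(1)^{\delta n/5}$. Rare colors account for at most $n/\sqrt{\log n}$ further edges. This proves the second claim.

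On a surface in $\cE_n$ with $k$ cusps, the formula for widths gives $\sum_i|\log l_i|\le Cn$. These parameters therefore range over a set of volume at most $(Cn)^k/k!$. Suppose that there are $j$ components, with Euler characteristics $-m_i$ and with $k_i$ cusps. Then $\sum m_i=n/2$. The sum of $\prod(m_i-1)!$ over the choices of the $m_i$ is at most $(n/2-1)!$, and the sum of $\prod1/k_i!$ is at most $j^k/k!$. By \eqref{eq:V} and \eqref{eq:meas}, the ratio of the measures of $\cE_n$ and $\cE_n^1$ is at most
\[
C\sqrt n\sum_{j\ge1}\frac{C^j}{j!}\sum_{k\ge0}\frac{(Cnj)^k}{k!^2}\le C\sqrt n\sum_{j\ge1}\frac{C^je^{2\sqrt{Cnj}}}{j!}=e^{o(n)}.\qedhere
\]
\end{proof}

\subsection{The second moment}
\begin{proof}[Proof of Proposition~\ref{prop:B}]
Pass to a subsequence along which the empirical distribution of $u$ converges. Its limit has a finite first moment. Keep the triangles whose cells lie in $[-A',A']$, where $A'\to\infty$ slowly. Only $o(n)$ triangles are lost, and \eqref{eq:UI} holds on the rest. Round the $\lambda$-lengths, as a function of their cells, to a finite set $\cL$. We take $\cL$ fine enough for this to be a $(1+o(1))$-bi-Lipschitz change. Apply Lemma~\ref{lem:finite} with $\delta\to0$. All these data vary slowly with $n$.

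Call the movable edges between kept triangles \emph{active}, and the other sides of kept triangles \emph{open}. For $X'\in\cC_n$ and a set $D$ of active edges, open both sides of each edge in $D$, and contract the other active edges. The result is a tensor $\Psi(X',D)$ indexed by the open sides. Let $\psi$ be the tensor product of the vectors $\psi_\lambda$ on these sides. With $\zeta=C\sqrt\delta$, put
\[
S(X')=\sum_{|D|\le2\zeta n}\zeta^{|D|}\langle\Psi(X',D),\psi\rangle.
\]
We take $X'$ uniform in $\cC_n$.

\smallskip\noindent\emph{First moment.}
Label the triangles independently, giving $(a_1,a_2,a_3)\in\cA^3$ a probability proportional to $T(a_1,a_2,a_3)\prod_i\psi_{\lambda_i}(a_i)$. Each normalizing constant is at least $(1-\delta)\Lambda$. Since $T$ has norm at most $\Lambda$, the marginal on each side is within $O(\sqrt\delta)$ of $\psi_\lambda^2$ in total variation, with an absolute constant.

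Consider a color with $N$ active edges. Let $\mu$ be the pointwise minimum of the marginals on its tails and on its heads. Its mass $|\mu|$ is at least $1-\zeta$. With probability tending to $1$, we can select, for every color and every label $a$, equally many tails and heads with that label, namely $N\mu(a)-o(N)$ of each. Require the random permutation to match the selected sides label by label, and let $D$ consist of the other edges. A matched edge with label $a$ carries the factor $\psi_\lambda(a)^{-2}$. By Stirling's formula, the color contributes a factor whose logarithm is $o(N)$ plus $N$ times
\[
\sum_a\mu(a)\log\frac{\mu(a)}{\psi_\lambda(a)^2}+(1-|\mu|)\log\bigl(\zeta(1-|\mu|)\bigr).
\]
The first sum is at least $|\mu|\log|\mu|$. So the whole expression is at least $-C\zeta\log(1/\zeta)$, and $\EE S\ge\Lambda^{n-o(n)}$.

\smallskip\noindent\emph{Second moment.}
Drop the restriction on $|D|$. Add to $\cA$ a letter standing for the insertion of $\sqrt\zeta\,\psi_\lambda$. The sum becomes a contraction of nonnegative tensors $\tilde T$ of norm at most $\tilde\Lambda=\Lambda(1+\zeta)^{3/2}$. Its square is the contraction of the tensors $\tilde T\otimes\tilde T$. These have norm at most $\tilde\Lambda^2$. Indeed, for functions $f_i$ of pairs of labels, nonnegativity gives
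\[
|(\tilde T\otimes\tilde T)(f_1,f_2,f_3)|\le\tilde\Lambda\sum_{a_1,a_2,a_3}\tilde T(a_1,a_2,a_3)\prod_i\|f_i(a_i,\cdot)\|\le\tilde\Lambda^2\prod_i\|f_i\|.
\]

A labeling of the sides by pairs contributes only if, in each color, the tails and the heads have the same empirical distribution $\nu$. There are $e^{o(n)}$ choices of these distributions. The permutation then respects the labels with probability at most $e^{o(n)}\prod_{\text{sides}}\sqrt{\nu(\text{label})}$. Each $\sqrt\nu$ is a unit vector. Summing triangle by triangle gives $\EE S^2\le\Lambda^{2n+o(n)}$.

By the Paley--Zygmund inequality, $S\ge\Lambda^{n-o(n)}$ with probability $e^{-o(n)}$.

\smallskip\noindent\emph{Short cycles.}
Put $R=\log\log\log n$. Any $j$ prescribed active pairings occur with probability at most $(e\log n/n)^j$. So the active edges contain $r$ disjoint cycles of the dual graph of length at most $R$ with probability at most $(C\log n)^{Rr}/r!$. For $r=\lceil n/\sqrt{\log n}\rceil$ this is at most $\exp(-cn\sqrt{\log n})$, and we discard this event. Then $o(n/R)$ edges lie on such cycles.

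In a product of symmetric groups on $O(n)$ letters, two sets of density $e^{-o(n)}$ are at Hamming distance $o(n)$, by Maurey's martingale argument \cite{Mau}. So some $X'$ as above agrees with some $X\in\cB_n$ on all but $o(n)$ edges. Choose $D$ with $\langle\Psi,\psi\rangle\ge\Lambda^{n-o(n)}$, where $\Psi=\Psi(X',D)$.

\smallskip\noindent\emph{Closing the open sides.}
Let $\tau$ be a uniform permutation of the open sides preserving their rounded $\lambda$-lengths. Glue each open side $i$ to the side $\tau(i)$ of a mirror copy, and call the result $Y_\tau$. Its contraction is $\langle\Psi,\tau\Psi\rangle$. The average of the operators $\tau$ is an orthogonal projection which fixes $\psi$. Hence
\[
\EE\langle\Psi,\tau\Psi\rangle\ge\langle\Psi,\psi\rangle^2\ge\Lambda^{2n-o(n)}.
\]
The preceding count of short cycles, with $C$ replaced by $C^R$, applies to the cycles through the new edges. We ignore here the $o(n/R)$ sides whose $\lambda$-length occurs fewer than $n/\log n$ times. Every contraction is at most $(\Lambda|\cA|^3)^{2n}$, so the exceptional permutations contribute negligibly.

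Hence some $Y=Y_\tau$ has contraction at least $\Lambda^{2n-o(n)}$, and has $o(n/R)$ edges on cycles of length at most $R$. It is a double of $X$. It has $O(n/R)$ cusps, and each multicurve in Lemma~\ref{lem:finite}(2) has $O(w_0n/R)$ components. Since $w_0$ and $C_*$ vary slowly, the factor $C_*^{|\alpha|}$ and the number of choices of peripheral components are both $e^{o(n)}$. The proposition follows.
\end{proof}

\subsection{One curve from many}
It is easy to join the pieces of a multi-geodesic into one simple curve. The difficulty is that this curve may collapse when it is tightened. We will see that only duplicated pieces can collapse, and that they carry little information.

\begin{lemma}\label{lem:geom}
In the setting of Proposition~\ref{prop:C}, the following hold in $X$.
\begin{enumerate}
\item Any $j$ centers lie on a connected graph of length $O(j\log(en/j))$, made of geodesic segments of length $O(\log n)$ between them.
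\item For fixed $R$, only $o(n)$ centers lie within distance $R$ of the free sides of $K$, or of a connected graph of length $o(n)$.
\item There is an edge $e_0$ with $u_{e_0}=O(1)$, crossed exactly once by a closed path through centers of length $O(\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the Poincar\'e inequality to cutoffs of balls. It shows that a ball of radius $r\ge1$ around a center has area at least $ce^{cr}$, unless it covers half of $X$. Order the centers so that each is as far as possible from the earlier ones. If the $i$-th is at distance $r_i$ from them, then the first $i$ are $r_i$-separated. So $r_i\le C\log(en/i)$. Join each center to the nearest earlier one.

(2) A ball of radius $R$ contains $O(e^R)$ centers, which settles the case of the graph. At distance $r$ from the midpoint of an edge $e$ we have
\begin{equation}\label{eq:along}
b\le u_e-r.
\end{equation}
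So at most $Ce^R(|u_e|+R+R'+1)$ centers with $b\ge-R'$ lie within distance $R$ of $e$. By \eqref{eq:UI}, the sum of this bound over the free sides is $o(n)$. By \eqref{eq:b}, only $O(n/R')$ centers have $b<-R'$. Let $R'\to\infty$.

(3) For a large constant $A$, more than $1.4\,n$ edges have $|u|\le A$ on both adjacent triangles. These edges contain a cycle of the dual graph of length $O(\log n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C}]
By Lemma~\ref{lem:count}, the multi-geodesics longer than $C_1n$ contribute at most $1$ to $Z_{Y,k}$ if $C_1$ is large. Let $\alpha$ be one of the others. We add $e_0$ to the free sides. Fix $\epsilon>0$, and choose $A$ so that at most $\epsilon n$ edges of $Y$ have $|\sigma_e|>A$. Call the remaining edges \emph{regular} if they are not free. From now on, only zigzags at regular edges are considered. A geodesic of length $\ell$ has at most $C_A\ell$ of them.

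Take the part of $\alpha$ in one of the two copies of $K$. Make its parallel components disjoint, and move it to $X$ by the bi-Lipschitz map. A \emph{system} is a family of disjoint subarcs of this image, with a positive integer weight on each of their zigzags, such that:
\begin{itemize}
\item there are $o(n)$ arcs, and the weight changes $o(n)$ times along them;
\item the total weight is at most $C_AC_1n$;
\item the signed weight at $e$ equals $x_e(\alpha)$ for all but $o(n)$ regular edges of this copy.
\end{itemize}
All bounds are uniform in $\alpha$. Cutting at $o(n)$ points destroys $o(n)$ zigzags, so it turns a system into a system.

To obtain a first system, cut along the free sides, and cut each component once. Discard the arcs shorter than $R$, where $R\to\infty$ slowly, and use the weight $1$. There remain $O(n/R)$ arcs. By Lemma~\ref{lem:geom}(2) and $k=o(n)$, the discarded zigzags lie at $o(n)$ edges.

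\smallskip\noindent\emph{Closing up a system.}
Trim each arc at its first and last core, and discard the arcs with no zigzag. By Lemma~\ref{lem:geom}, there is a connected graph $\Sigma$ of length $o(n)$ containing all endpoints and the closed path in (3). Let $R\to\infty$ slowly again. By the coarea formula, for some $r\in[R,2R]$ the arcs meet the boundary of the $r$-neighborhood $N$ of $\Sigma$ only $O(n/R)$ times. Delete their parts in $N$. By Lemma~\ref{lem:geom}(2), we still have a system.

The new endpoints can be joined to $\Sigma$ inside $N$ with total length $o(n)$. Move each of them a distance $1$ towards $\Sigma$, and then to the nearest point of a maximal $\frac12$-separated subset of $N$. That subset has $O(e^r(1+\operatorname{length}\Sigma))$ points, and we join those that are used to $\Sigma$.

Cut the resulting graph along $e_0$. It lies within $O(\log n)$ of every center. By \eqref{eq:along}, the cuts lie in a segment of $e_0$ of length $O(\log n)$. Add a parallel copy of this segment on each side of $e_0$, close enough to miss the arcs. The path in (3) joins the two sides, so the graph is connected again.

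Take a subtree whose leaves are the endpoints of the arcs. Double each edge of the tree which has an even number of leaves on either side. Together with the arcs, this is a connected embedded graph with even degrees. Such a graph has a non-crossing Euler circuit: choose non-crossing connections at the vertices, and merge different circuits where they are adjacent. We obtain a simple closed curve, disjoint from $e_0$, made of the arcs and of $o(n)$ connecting paths of total length $o(n)$.

\smallskip\noindent\emph{Tightening.}
Each arc is a reduced path in the dual graph. So is each connecting path, once it is replaced by a geodesic with the same endpoints. Consider the cyclic reduction of a concatenation of $j$ reduced paths. It cuts them into $O(j)$ pieces, each of which either survives or cancels against an inverse piece. Cut the arcs accordingly. The connecting paths contain $o(n)$ zigzags, so only $o(n)$ zigzags cancel against them.

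Suppose that the pairs of arcs which cancel each other contain more than $\epsilon n$ zigzags. The two arcs of a pair have the same zigzags, with the same signs. Delete one arc from each pair, and add its weights to those of the other. This gives a system with at least $\epsilon n/2$ fewer zigzags, and we close it up afresh.

This can happen only a bounded number of times. In the last round, all but $\epsilon n+o(n)$ zigzags of the system survive. Let $\beta$ be the geodesic representative of the last curve, taken to be empty if the curve is trivial or peripheral. It is simple and disjoint from $e_0$.

\smallskip\noindent\emph{Recovering $\alpha$.}
Do this for both copies of $K$. We obtain $\beta_1,\beta_2$ with
\[
\ell_X(\beta_1)+\ell_X(\beta_2)\le\ell_Y(\alpha)+o(n).
\]
Give the surviving zigzags of $\beta_i$ their weights, and its other zigzags the weight $0$. This is a function on $O(n)$ cyclically ordered points, with $o(n)$ jumps and sum $O(n)$. There are $e^{o(n)}$ such functions.

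The two functions determine $x_e(\alpha)$ outside a set $D$ of at most $4\epsilon n$ edges of $Y$. By Lemma~\ref{lem:count} and \eqref{eq:UI}, the set $D$ and the values on it can be chosen in at most $e^{\epsilon'n}$ ways, where $\epsilon'\to0$ as $\epsilon\to0$. So each pair $(\beta_1,\beta_2)$ comes from at most $e^{\epsilon'n+o(n)}$ multi-geodesics. Sum over the pairs, and let $\epsilon\to0$.
\end{proof}

\section{Counting}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
\emph{Lower bound.} Let $X$ be closed and let $p\in X$. By the Schwarz lemma, the complete hyperbolic metric on $X\smallsetminus p$ is larger than that of $X$. An edge $e_0$ of $X\smallsetminus p$ closes up to an essential simple loop in $X$. Essential curves disjoint from this loop stay essential in $X$. Two distinct ones become isotopic only if both are parallel to the loop. Hence $Z_X(s)\ge\frac12Z^*_{X\smallsetminus p}$.

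The same comparison of metrics shows that a holomorphic quadratic differential on $X$ has smaller Weil--Petersson norm on $X\smallsetminus p$. So the forgetful map $\cM_{g,1}\to\cM_g$ is $1$-Lipschitz. Its fibers have area $2\pi^2(2g-2)$, because the Weil--Petersson class is $2\pi^2\kappa_1$. By the coarea formula and \eqref{eq:V}, the probability of a subset of $\cM_g$ is at most $C$ times the probability of its preimage. Theorem~\ref{thm:cusp} and Proposition~\ref{prop:Lambda} now give $\log Z_X(s)\ge(2g-2)F(s)-o(g)$ with probability tending to $1$.

\emph{Upper bound.} Put $W(x,y)=V_{g-1,2}(x,y)+\sum_{i=1}^{g-1}V_{i,1}(x)V_{g-i,1}(y)$. Mirzakhani's integration formula and recursion \cite{Mir07} give
\[
\EE Z_X(s)\le\frac C{V_{g,0}}\int_0^\infty W(\ell,\ell)\,\ell e^{-s\ell}\,d\ell,
\qquad
\frac d{dL}\bigl(LV_{g,1}(L)\bigr)\ge c\iint_{x+y\le L}xy\,W(x,y)\,dx\,dy.
\]
Take $L=2\ell+2$ and restrict the last integral to $[\ell,\ell+1]^2$. This shows that $W(\ell,\ell)\le CgV_{g,1}(2\ell+2)$. Integrating term by term and using Theorem~\ref{thm:W}, we get
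\[
\EE Z_X(s)\le g^C\max_k\frac{a_k}{a_0}\Bigl(\frac2s\Bigr)^{2k}\le\exp\Bigl(o(g)+2\sum_{k:\,s_k>s}\log\frac{s_k}s\Bigr).
\]
The number of $k$ with $s_k>\sigma$ is $g\sigma t(\sigma)+O(1)$. So the exponent equals
\[
2g\int_s^1t(\sigma)\,d\sigma+o(g)=2gF(s)+o(g).
\]
Markov's inequality finishes the proof.
\end{proof}

Comparing the two bounds also shows that $\Lambda^2=e^{F(s)}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality $N_X(L)\le e^{sL}Z_X(s)$ gives the upper bound. For the lower bound, take a small $\epsilon>0$, and choose $s$ with $t(s)=t-\epsilon$. Apply Theorem~\ref{thm:Z} at $s$ and at $s\pm\delta$, for a small $\delta>0$. Since $F'(s)=-t(s)$, the geodesics with $\ell/(2g-2)\notin[t-2\epsilon,t]$ contribute an exponentially small part of $Z_X(s)$, with probability tending to $1$. On this event,
\[
\frac{\log N_X((2g-2)t)}{2g-2}\ge s(t-2\epsilon)+F(s)-o(1)\ge h(t)-2\epsilon-o(1).\qedhere
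\]
\end{proof}

\begin{example}
The value $s=1/2$ corresponds to $t=\pi^2/2$, and $F(1/2)=\log\pi$. So a typical surface of large genus has
\[
\bigl(\pi e^{\pi^2/4}\bigr)^{2g+o(g)}
\]
simple closed geodesics of length at most $\pi^2(g-1)$.
\end{example}

\begin{thebibliography}{99}
\bibitem{AH} F.~Arana-Herrera, \emph{Counting hyperbolic multigeodesics with respect to the lengths of individual components and asymptotics of Weil--Petersson volumes}, Geom. Topol. 26 (2022).
\bibitem{BL} F.~Bonahon and X.~Liu, \emph{Representations of the quantum Teichm\"uller space and invariants of surface diffeomorphisms}, Geom. Topol. 11 (2007).
\bibitem{CW} N.~Curien and W.~Werner, \emph{The Markovian hyperbolic triangulation}, J. Eur. Math. Soc. 15 (2013).
\bibitem{DS} B.~Dozier and J.~Sapir, \emph{Counting geodesics on expander surfaces}, arXiv:2304.07938.
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity I}, Comm. Math. Phys. 62 (1978).
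\bibitem{GSV} A.~Galanis, D.~\v Stefankovi\v c and E.~Vigoda, \emph{Inapproximability for antiferromagnetic spin systems in the tree non-uniqueness region}, J. ACM 62 (2015).
\bibitem{Hide} W.~Hide, \emph{Spectral gap for Weil--Petersson random surfaces with cusps}, Int. Math. Res. Not. (2023), arXiv:2107.14555.
\bibitem{Liu} M.~Liu, \emph{Length statistics of random multicurves on closed hyperbolic surfaces}, arXiv:1912.11155.
\bibitem{Mau} B.~Maurey, \emph{Construction de suites sym\'etriques}, C. R. Acad. Sci. Paris 288 (1979).
\bibitem{Mir07} M.~Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).
\bibitem{Mir08} M.~Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).
\bibitem{Mir13} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).
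\bibitem{MP} M.~Mirzakhani and B.~Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).
\bibitem{MZ} M.~Mirzakhani and P.~Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015).
\bibitem{OS} K.~Osterwalder and R.~Schrader, \emph{Axioms for Euclidean Green's functions}, Comm. Math. Phys. 31 (1973).
\bibitem{Pen87} R.~Penner, \emph{The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. 113 (1987).
\bibitem{Pen92} R.~Penner, \emph{Weil--Petersson volumes}, J. Differential Geom. 35 (1992).
\bibitem{SSS} P.~Saad, S.~Shenker and D.~Stanford, \emph{JT gravity as a matrix integral}, arXiv:1903.11115.
\bibitem{W} Q.~Wang, Z.~Li, B.~Qiu, S.~Wang, Y.~Zhong, K.~Chen and R.~Xia, \emph{Uniform large-genus asymptotics of Weil--Petersson volumes}, arXiv:2610.35492.
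\bibitem{WX} Y.~Wu and Y.~Xue, \emph{Prime geodesic theorem and closed geodesics for large genus}, arXiv:2209.10415.
\end{thebibliography}

\end{document}
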